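# On the Poisson Representation for Invariant Correlation Measures and Davidson's Conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the correlation measures with densities that are invariant under free motion on the line. Let $\mu$ be a point process of locally finite intensity in $X=\mathbb R^d$, $d\ge2$, invariant under the maps $(a,v,y)\mapsto(a+vt-x,v,y)$. We prove that if $\mu$ has correlation functions of all orders, then it is a mixture of Poisson measures. No bound on the correlation functions is assumed, and no mixing or entropy condition. Thus Davidson's conjecture on stationary line processes, which is false in general, holds for all line and hyperplane processes with correlation functions. Likewise, the only $\mathrm{SL}_d(\mathbb R)\ltimes\mathbb R^d$-invariant point processes with correlation functions are the mixed Poisson ones. These statements follow from a dichotomy that needs no densities. An ergodic line process without parallel lines is either Poisson, or it contains, for every $n$, $n$ lines whose slopes lie in a universal subset of $\mathbb R^n$ of Hausdorff dimension bounded independently of $n$. The proof is a variational argument on the self-joinings of $\mu$.

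2020 *Mathematics Subject Classification.* Primary 60G55, 60D05. Secondary 37A17, 82C22.

## 1 Introduction

Let $\Gamma_X$ and $\Gamma_{X,0}$ be the spaces of locally finite and of finite subsets of $X=\mathbb R^d$. The correlation measure $\rho_\mu$ of a probability measure $\mu$ on $\Gamma_X$ assigns to $A\subset\Gamma_{X,0}$ the mean number of finite subconfigurations lying in $A$. We say that $\mu$ *has correlation functions* if every $n$-point part of $\rho_\mu$ is absolutely continuous.

Criteria for a given measure $\rho$ to be a correlation measure were found by A. Lenard [13] and, in terms of $\star$-positive definiteness, in [11, 1, 14]. Each consists of infinitely many inequalities. In applications, the candidates $\rho$ arise as solutions of linear equations expressing a symmetry or stationarity. One then wants to know which solutions satisfy the inequalities.

We answer this question for free motion. For particles with positions $a_i\in\mathbb R$ and velocities $v_i\in\mathbb R$, the correlation functions of a homogeneous stationary state solve
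$$\sum_{i=1}^n\partial_{a_i}k^{(n)}=0,\qquad \sum_{i=1}^nv_i\,\partial_{a_i}k^{(n)}=0.\tag{1}$$
These equations force $k^{(2)}$ to be independent of the positions. For $n\ge3$, however, they are solved by any function of the velocities and of the areas of the triangles with vertices $(a_i,v_i)$. We show that positivity excludes every such dependence on the positions.

Since the trajectories are lines, this is also a classical problem of stochastic geometry. R. Davidson [3] conjectured that a stationary line process with finite second moments and no parallel lines is a mixture of Poisson processes. The second-order theory is due to him and K. Krickeberg [12]. O. Kallenberg [9] disproved the conjecture by means of a random lattice in the $(a,v)$-plane.

The positive results known to us are of two kinds. F. Papangelou [16] and Kallenberg [10] assume regularity of the conditional intensity given the entire exterior configuration. G. Eyink and H. Spohn [4] assume finite entropy density. Neither hypothesis follows from the existence of correlation functions, which is a local property. For instance, the rigid processes of [7] have smooth correlation functions.

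A related question, due to J. Marklof, asks for all point processes invariant under $\mathrm{SL}_d(\mathbb R)\ltimes\mathbb R^d$. The invariant measures on cut-and-project sets were classified in [17], and the analogue on $\mathbb Z^d$ was treated in [5].

Our main result, Theorem 1, shows that every counterexample to Davidson's conjecture shares one feature with Kallenberg's. For some $D$ and every $n$, it contains $n$ lines whose slopes lie in a fixed set of dimension at most $D$. Consequently (Theorem 2), a stationary process with correlation functions satisfies
$$\rho_\mu\big|_{\Gamma_X^{(n)}}=\frac1{n!}\int(da\otimes m)^{\otimes n}\,\nu(dm)\tag{2}$$
for a probability measure $\nu$ on velocity distributions. This settles both questions for processes with correlation functions. We do not obtain an algebraic description of the exceptional processes, and we do not treat free motion in more than one space dimension.

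In Section 2, we express the failure of the Poisson property as a failure of Jensen's inequality for a separately concave function. We then maximize a corresponding energy over averages of coupled copies of $\mu$. The energy is strictly concave up to a Hilbert–Schmidt term, so a near-maximizer has only boundedly many separated neighbours. In Section 3, we transfer this property to configurations in a large disc. In Section 4, we iterate over scales. This leaves only polynomially many patterns in a disc of radius $T$, and the theorems foll.

Several ingredients have known sources. Joinings go back to H. Furstenberg [6]. Lemma 2 is a form of the Davidson–Krickeberg theorem. Lemmas 5 and 6 use velocity averaging in the sense of [8]. The use of separately concave functions was suggested by [15, 18], and the passage from compactness at each scale to finite dimension by [2].

## 2 The energy of a self-joining and the corresponding compactness property

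Let $d\ge2$. We write the points of $X$ as $p=(a,v,y)$, where $a,v\in\mathbb R$ and $y\in\mathbb R^{d-2}$. The point $p$ represents the line $x=a+vt$, with *slope* $v$ and mark $y$. The plane of points $z=(x,t)$ acts on $X$, and hence on $\Gamma_X$, by
$$\theta_zp:=(a+vt-x,v,y).$$
We consider probability measures $\mu$ on $\Gamma_X$ satisfying the following assumptions.

- **(A1)** *Stationarity:* $\mu$ is invariant under all $\theta_z$.
- **(A2)** *Finite intensity:* $\int|\gamma\cap\Lambda|\,\mu(d\gamma)<\infty$ for each compact $\Lambda\subset X$.
- **(A3)** *No parallel lines:* almost surely, distinct points of $\gamma$ have distinct slopes.

Almost every ergodic component of $\mu$ again satisfies (A1)–(A3). In Sections 2 and 3, $\mu$ is ergodic. Its intensity has the form $da\otimes m(dv,dy)$. The measure $m$ gives no mass to a single slope, since otherwise stationarity would produce parallel lines.

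Let $\Omega_k$ be the set of $k$-tuples $\omega=(\gamma_1,\dots,\gamma_k)$ of configurations, each without parallel lines. We regard $\omega$ as the disjoint union of the $\gamma_r$. A *joining* is an ergodic invariant probability measure $P$ on some $\Omega_k$, all of whose marginals equal $\mu$. Lines from different $\gamma_r$ may be parallel.

Fix $g\in C_0^\infty(X)$ with $0\le g\le1$, and $r_0\in\mathbb N$ with $\operatorname{supp}g\subset(-r_0,r_0)^d$. Let $\sigma$ be the image of $g\,da\,dm$ under $p\mapsto v$. It is a finite measure without atoms. Set
$$\lambda(\omega,v):=\frac1k\sum_{p\in\omega:\ v_p=v}g(p)\in[0,1],\qquad u_I(\omega):=\sum_{v\in I}\lambda(\omega,v),\qquad u:=u_{\mathbb R}.$$
Then $\mathbb E u_I=\sigma(I)$ for every joining. Let $B_T$ be the disc of radius $T$ centred at the origin, $B:=B_1$, and let $\operatorname{Av}_T$ denote the mean over $B_T$.

We begin by counting crossings. Let $T=T_n\to\infty$. A *system of strips* consists, for each $n$, of nonnegative Borel functions $f_b$ on $\mathbb R^2$ with axes $x=a_b+v_bt$. We require the functions and the slopes to be uniformly bounded, and the following two conditions to hold.

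(a) On each region $|t|\le cT$, with a constant $C$ independent of $n$ and $b$, the function $f_b$ vanishes where $|x-a_b-v_bt|>C$, and
$$|f_b(x+v_b\tau,t+\tau)-f_b(x,t)|\le C|\tau|/T.$$

(b) The measures $T^{-1}\sum_b\delta_{(a_b/T,v_b)}$ are bounded on compact sets. With $w_b(s):=\int f_b(x,sT)\,dx$, we have for each $s$ the vague convergence
$$T^{-1}\sum_bw_b(s)\,\delta_{(a_b/T,v_b)}\to\xi(a,v,s)\,da\,\sigma(dv),$$
where $\xi$ is bounded and continuous in $s$.

We put $F:=\sum_bf_b$ and
$$h_\xi(x,s):=\int\xi(x-vs,v,s)\,\sigma(dv).$$

**Lemma 1.** *The functions $F(T\,\cdot)$ converge vaguely to $h_\xi$. If the slopes of two systems of strips lie in sets at positive distance, then $\operatorname{Av}_T(FF')\to\operatorname{Av}_1(h_\xi h_{\xi'})$.*

*Proof.* The first statement follows by integrating (b) over $s$.

Suppose that the axes of $f_b$ and $f'_{b'}$ cross at $T(x,s)$. Their product is supported within a bounded distance of this point. There, each factor differs by $O(1/T)$ from a function constant in the direction of its axis. Hence
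$$\int f_bf'_{b'}\,dz=\frac{w_b(s)w'_{b'}(s)}{|v_b-v_{b'}|}+O(1/T).$$
There are $O(T^2)$ relevant pairs, and the functions $w_b,w'_{b'}$ are uniformly Lipschitz on bounded intervals. So $T^{-2}\int_{B_T}FF'$ tends to
$$\iint\mathbf 1_B(x,s)\,\frac{\xi(a,v,s)\,\xi'(a',v',s)}{|v-v'|}\,da\,\sigma(dv)\,da'\,\sigma(dv')=\int_Bh_\xi h_{\xi'}.\tag{3}$$
Here $(x,s)$ is the crossing point of the lines $(a,v)$ and $(a',v')$, and the pairs crossing on $\partial B$ form a null set. The equality in (3) is the change of variables $(a,a')\mapsto(x,s)$. ∎

A *line field* is a Borel function $f(\omega,v)$ such that $|f|\le C\lambda$ and $f(\theta_{(vt,t)}\omega,v)=f(\omega,v)$ for all $t$. Given a joining, we write $\langle f\rangle:=\mathbb E\sum_vf(\omega,v)$.

**Lemma 2.** *For every joining and all line fields $f,f'$,*
$$\mathbb E\sum_{v\ne v'}f(\omega,v)f'(\omega,v')=\langle f\rangle\langle f'\rangle.\tag{4}$$
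*In particular, the variance of $\sum_vf(\omega,v)$ is $\langle f^2\rangle$.*

*Proof.* We may suppose that $f,f'\ge0$. Since $\sigma$ has no atoms, we may also suppose that they are supported on sets of slopes at positive distance.

For $p\in\omega$, put
$$f_p(z):=g(\theta_zp)\,\frac{f(\theta_z\omega,v_p)}{k\lambda(\theta_z\omega,v_p)},\qquad 0/0:=0.$$
This function is constant in the direction of the line $p$, and $F(z)=\sum_pf_p(z)=\sum_vf(\theta_z\omega,v)$. By Birkhoff's theorem for the translations in $x$, (b) holds almost surely, with a limit independent of $a$ and $s$. A translation in $t$ preserves the $w_p$ and moves the $a_p$ by bounded amounts. The limit is therefore $\theta$-invariant, hence deterministic, and $h_\xi=\langle f\rangle$.

Lemma 1 now gives $\operatorname{Av}_T(FF')\to\langle f\rangle\langle f'\rangle$ almost surely. The ergodic theorem for nonnegative functions yields (4). ∎

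Applying Lemma 2 with $k=1$ and arbitrary $g$, we see that the number of points in a compact set has a finite second moment. Moreover, $u$ is an average of $k$ variables with a fixed law. By convexity,
$$u^2\text{ is uniformly integrable over the class of all joinings.}\tag{5}$$

From now until the end of Section 3, we suppose that $\mu$ is not Poisson.

**Lemma 3.** *One can choose $g$, a partition $I_1,\dots,I_q$ of $[-r_0,r_0]$ into intervals, and a smooth function $G\le1$ on $[0,\infty)^q$ with the following properties. The derivatives of $G$ of orders $1,2,3$ are bounded, $\partial_j^2G\le0$ for each $j$, and $\mathbf u:=(u_{I_1},\dots,u_{I_q})$ satisfies*
$$\mathbb E_\mu G(\mathbf u)>G(\mathbb E_\mu\mathbf u).$$

*Proof.* The generating functional determines $\mu$. So there is $g$ with
$$\mathbb E_\mu\prod_{p\in\gamma}(1-g(p))\ne e^{-\sigma(\mathbb R)}.$$
Take a smooth $\chi$ with $|\chi|\le1$, equal to $1-s$ on $[0,3/2]$ and constant on $[3,\infty)$. Take a smooth convex $\phi$ that vanishes on $[0,1]$, is affine on $[4,\infty)$, and satisfies $\phi''\ge|\chi''|$. For either sign,
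$$G(s_1,\dots,s_q):=\pm\prod_j\chi(s_j)-\sum_j\phi(s_j)$$
has the required bounds and satisfies $\partial_j^2G\le0$.

Let the mesh of the partition tend to zero. By (A3), each interval eventually contains the slope of at most one point of $\gamma\cap\operatorname{supp}g$. Also $\sum_j\phi(u_{I_j})\le Cu$. Dominated convergence gives $\mathbb E_\mu G(\mathbf u)\to\pm\mathbb E_\mu\prod(1-g(p))$. On the other hand, $G(\mathbb E_\mu\mathbf u)\to\pm e^{-\sigma(\mathbb R)}$. It remains to choose the sign. ∎

We fix these data. For $\kappa>0$, define the *energy* of a joining by
$$\mathcal E(P):=\mathbb E_PG(\mathbf u)-\kappa\langle\lambda^{3/2}\rangle,$$
and let $\mathcal E_*\le1$ be its supremum over all $k$ and all joinings. Choose $\kappa,\beta>0$ so that $\mathcal E(\mu)\ge G(\mathbb E\mathbf u)+2\beta$. The vector $\mathbb E\mathbf u$ is the same for all joinings, and $G$ is Lipschitz. Hence, by Lemma 2, there is $\beta_1>0$ such that
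$$\mathcal E(P)\ge\mathcal E_*-\beta\quad\text{implies}\quad\langle\lambda^2\rangle\ge\beta_1.\tag{6}$$

A *joining of $M$ copies of $P$* is a joining $(\omega^1,\dots,\omega^M)$ in which each block $\omega^i$ has law $P$. We write $\lambda^i,u^i,\mathbf u^i$ for the functions of $\omega^i$. By Lemma 2,
$$\Delta^{il}:=\langle(\lambda^i-\lambda^l)^2\rangle=\mathbb E(u^i-u^l)^2=\mathbb E|\mathbf u^i-\mathbf u^l|^2.\tag{7}$$

The next lemma is the main step. It is essential that its constants do not depend on $P$ or $k$.

**Lemma 4.** *There exist $M\in\mathbb N$ and $\Delta_*>0$ with the following property. Let $\mathcal E(P)\ge\mathcal E_*-\varepsilon$, and let a joining of $M$ copies of $P$ satisfy*
$$\Delta_0/2\le\Delta^{il}\le\Delta_0\quad(i\ne l)$$
*for some $\Delta_0\le\Delta_*$. Then $\Delta_0\le64\varepsilon/\kappa$.*

*Proof.* In this proof, $C$ denotes constants depending only on $G$.

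*Step 1: the midpoint.* Fix $i\ne l$ and put
$$Q:=\big\langle(\lambda^i-\lambda^l)^2\max(\lambda^i,\lambda^l)^{-1/2}\big\rangle\ge\Delta^{il}.$$
The pair $(\omega^i,\omega^l)$ is itself a joining, and its function $\lambda$ is $(\lambda^i+\lambda^l)/2$. Its energy is at most $\mathcal E(P)+\varepsilon$.

For $s,s'\ge0$, we have
$$\frac{s^{3/2}+s'^{3/2}}2-\Big(\frac{s+s'}2\Big)^{3/2}\ge\frac3{32}\,\frac{(s-s')^2}{\sqrt{\max(s,s')}}.$$
Taylor's formula and the inequalities $\partial_j^2G\le0$ give
$$\frac{G(\mathbf s)+G(\mathbf s')}2-G\Big(\frac{\mathbf s+\mathbf s'}2\Big)\le\sum_{j\ne j'}c_{jj'}(\mathbf s,\mathbf s')(s_j-s'_j)(s_{j'}-s'_{j'}).$$
The coefficients $c_{jj'}$ are weighted integrals of $\partial_j\partial_{j'}G$ over the segment $[\mathbf s,\mathbf s']$, so they are bounded and Lipschitz. Writing $f[j]:=\sum_{v\in I_j}f(\omega,v)$ for a line field $f$, we obtain
$$\frac{3\kappa}{32}Q\le\varepsilon+\sum_{j\ne j'}\mathbb E\Big(c_{jj'}(\mathbf u^i,\mathbf u^l)\,(\lambda^i-\lambda^l)[j]\,(\lambda^i-\lambda^l)[j']\Big).\tag{8}$$

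*Step 2: removal of small amplitudes.* For $\alpha\in(0,1)$, write $\lambda^i-\lambda^l=e+e_0$, where
$$e:=(\lambda^i-\alpha)_+-(\lambda^l-\alpha)_+,\qquad e_0:=\min(\lambda^i,\alpha)-\min(\lambda^l,\alpha).$$
Clearly $\langle e^2\rangle\le\Delta^{il}\le Q$. Considering separately the cases $\max(\lambda^i,\lambda^l)\le2\alpha$ and $\max(\lambda^i,\lambda^l)>2\alpha$, one gets $\langle e_0^2\rangle\le\sqrt{2\alpha}\,Q$.

The variables $e[j]$ and $e_0[j]$ have mean zero, since the two blocks have the same law. By Lemma 2, the terms of (8) containing $e_0$ therefore total at most $C\alpha^{1/4}Q$. Fix $\alpha$ so that $C\alpha^{1/4}\le\kappa/32$. Since $Q\ge\Delta_0/2$,
$$\frac\kappa{32}\Delta_0\le\varepsilon+\sum_{j\ne j'}\mathbb E\big(c_{jj'}(\mathbf u^i,\mathbf u^l)\,e[j]\,e[j']\big).\tag{9}$$
Put $\vartheta:=\kappa/(192q^2)$. It suffices to find $i\ne l$ for which each term of the last sum is at most $3\vartheta\Delta_0$.

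*Step 3: freezing the coefficients.* Let $r:=|c_{jj'}(\mathbf u^i,\mathbf u^l)-c_{jj'}(\mathbf u^1,\mathbf u^1)|$. Then $r\le C$, and $\mathbb Er^2\le C\Delta_0$ by (7). The number of slopes with $e\ne0$ is at most $(u^i+u^l)/\alpha$. Apply the Cauchy–Schwarz inequality to $\mathbb E\sum_{v\in I_j}\sum_{v'\in I_{j'}}$, and then (4). This gives
$$\mathbb E\big(r\,|e[j]\,e[j']|\big)\le\alpha^{-1}\big(\mathbb E\,r^2(u^i+u^l)^2\big)^{1/2}\,\Delta_0.$$
By (5), the right-hand side is at most $\vartheta\Delta_0$ if $\Delta_*$ is small enough.

*Step 4: a Hilbert–Schmidt form.* Let $H_j$ be the span of the line fields $f^i_j:=(\lambda^i-\alpha)_+\mathbf 1_{I_j}$, $i\le M$, with scalar product $\langle ff'\rangle$. Its elements vanish outside $A:=\{\max_i\lambda^i>\alpha\}$. We have
$$\mathbf 1_A\le\frac2\alpha\lambda^1+\frac4{\alpha^2}\sum_i(\lambda^i-\lambda^1)^2.$$
So, provided that $\Delta_*\le1/M$, we get $\langle\mathbf 1_A\rangle\le2\sigma(\mathbb R)/\alpha+4/\alpha^2$.

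For $j\ne j'$, consider on $H_j\times H_{j'}$ the form
$$\mathcal B_{jj'}(f,f'):=\mathbb E\big(c_{jj'}(\mathbf u^1,\mathbf u^1)\,f[j]\,f'[j']\big).$$
Let $f$ and $f'$ run through orthonormal bases. By (4), the products $f(\omega,v)f'(\omega,v')$ are orthonormal with respect to $\mathbb E\sum_{v\in I_j}\sum_{v'\in I_{j'}}$. Apply Bessel's inequality to the function $c_{jj'}\mathbf 1_A(\omega,v)\mathbf 1_A(\omega,v')$. It shows that the Hilbert–Schmidt norm of $\mathcal B_{jj'}$ is at most $C\langle\mathbf 1_A\rangle\le C_1$, where $C_1$ is independent of $M$ and $P$.

Let $\Pi_{jj'}$ be the projection in $H_j$ onto the singular vectors of $\mathcal B_{jj'}$ with singular value greater than $\vartheta$. Its rank is at most $(C_1/\vartheta)^2$. The vectors $f^i_j-f^1_j$ have norm at most $\sqrt{\Delta_0}$. If $M$ is large in terms of $C_1,\vartheta,q$, the pigeonhole principle gives $i\ne l$ such that
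$$\|\Pi_{jj'}(f^i_j-f^l_j)\|\le\vartheta\sqrt{\Delta_0}/C_1\quad\text{for all }j\ne j'.$$
For this pair, $|\mathcal B_{jj'}(e\mathbf 1_{I_j},e\mathbf 1_{I_{j'}})|\le2\vartheta\Delta_0$. We choose first $M$ and then $\Delta_*$. Step 3 and (9) give $\kappa\Delta_0/64\le\varepsilon$. ∎

## 3 Configurations in a large disc

For $\omega,\omega'\in\Omega_k$, define the pseudometric
$$d_T(\omega,\omega')^2:=\operatorname{Av}_T\big(u(\theta_z\omega)-u(\theta_z\omega')\big)^2.$$
We will deduce from Lemma 4 a packing bound for $d_T$. Averaging over large discs produces couplings that need not be ergodic, so we must control their ergodic components.

We first specify when a tuple looks typical at scale $T$. For $L,R\in\mathbb N$ and rational $\delta>0$, introduce three counts.

- $N_L(\omega)$ is the number of points of $\omega$ in $[-L,L]^d$.
- $V_{L,\delta}(\omega)$ is the number of ordered pairs of these points with $0<|v-v'|\le\delta$.
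- $W_{L,R}(\omega)$ is the number of these points for which $\omega$ contains a point with $v'=v$ and $|a'-a|>R$.

Under any joining $P$, we have $\mathbb EV_{L,\delta}\to0$ as $\delta\to0$, and $\mathbb EW_{L,R}\to0$ as $R\to\infty$.

Let $\mathcal F$ consist of these functions, the functions $N_L^2\mathbf 1_{\{N_L>K\}}$ for $K\in\mathbb N$, and a countable convergence-determining family of bounded continuous functions on $\Omega_k$. Let $\mathbf S_T(\omega)\in\mathbb R^{\mathbb N}$ list the numbers
$$\operatorname{Av}_{cT}\Phi(\theta_z\omega),\qquad T^{-1}\sum_{p\in\omega}\psi(a_p/T,v_p,y_p).$$
Here $\Phi\in\mathcal F$, $c>0$ is rational, and $\psi$ runs through a countable family of compactly supported continuous functions determining vague convergence. Let $\mathbf S(P)$ list the corresponding numbers $\mathbb E_P\Phi$ and $k\int\psi\,da\,dm$. The map $\mathbf S_T$ does not depend on $\mu$ or $g$.

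By the ergodic theorem and the argument of Lemma 2,
$$\mathbf S_T(\omega)\to\mathbf S(P)\quad\text{for }P\text{-almost all }\omega.\tag{10}$$

Given $T=T_n\to\infty$, we call a sequence $\omega=\omega_n$ *generic* if $\mathbf S_T(\omega)\to\mathbf S(P)$. Along a generic sequence, $N_L^2(\theta_z\omega)$ is uniformly integrable over $z\in B_{cT}$, with a modulus depending only on $P$ in the limit.

Take generic sequences $\omega^1,\dots,\omega^M$, and let $z$ be uniform in $B$. Along a subsequence, the laws of $(z,\theta_{Tz}\omega^1,\dots,\theta_{Tz}\omega^M)$ converge to a measure $J$. This measure is invariant under the action of $\theta$ on the configurations. Almost every ergodic component of $J$ has constant $z$ and is a joining of $M$ copies of $P$. Evaluating (7) in each component makes $\Delta^{il}$ a random variable under $J$, and
$$d_T(\omega^i,\omega^l)^2\to\mathbb E_J\Delta^{il}.\tag{11}$$

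We will show that $\Delta^{il}$ is close to a function of $z$ from the following class. Let $\mathcal H_R$ be the set of restrictions to $B$ of the functions $h_\xi$ for which $0\le\xi\le2$, $\xi$ is Lipschitz in $s$ with constant $2R\|\partial_ag\|_\infty$, and
$$\xi(a,v,s)\le6\,\xi\big(a,v,\tfrac{s+s'}2\big)+3\,\xi(a,v,s')\quad\text{for all }s,s'.\tag{12}$$

**Lemma 5.** 1) *The set $\mathcal H_R$ is precompact in $L^1(B)$.*

2) *For each $\vartheta>0$ there is $C_\vartheta$, independent of $R$, such that every $h\in\mathcal H_R$ satisfies*
$$\operatorname{Av}_1h^2\le\vartheta\operatorname{Av}_1h+C_\vartheta(\operatorname{Av}_1h)^2.$$

*Proof.* 1) By the Lipschitz bound, any sequence $\xi_n$ has a subsequence converging weak-$*$ to some $\xi$ for every $s$. Then $h_{\xi_n}\to h_\xi$ weakly in $L^2(B)$.

Divide the slopes into short intervals $I$ and expand $\int_Bh_{\xi_n}^2$ accordingly. The terms coming from non-adjacent intervals converge, by (3) and equicontinuity in $s$. The remaining terms total at most $C\sum_I\sigma(I)^2$, which is arbitrarily small. Hence the norms converge, and the convergence is strong.

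2) For a line $\ell=(a,v)$, let $|\ell|$ be the length of the time interval it spends in $B$. Let $\bar\xi(\ell)$ be the mean of $\xi(\ell,\cdot)$ over this interval. Then
$$\int_Bh=\int|\ell|\,\bar\xi(\ell)\,da\,\sigma(dv).$$
Averaging (12) over $s'$ gives $\xi(\ell,s)\le15\,\bar\xi(\ell)$ on the same interval.

Write $h=h_1+h_2$, where $h_1$ comes from the lines with $|\ell|<\delta$. The chord through $z\in B$ with unit direction $e$ has length $2(1-|z|^2+(z\cdot e)^2)^{1/2}$. So the short chords through $z$ have directions in a uniformly small arc. Since $\sigma$ has no atoms, we can choose $\delta$ so that $h_1\le\vartheta/2$ on $B$ and $2\sigma([v-\delta,v+\delta])\le\vartheta/2$ for all $v$.

Then $h^2\le2h_1^2+2h_2^2\le\vartheta h+2h_3$, where $h_3$ is the part of $h_2^2$ coming from pairs with $|v-v'|>\delta$. By the change of variables in (3),
$$\int_Bh_3\le\delta^{-1}\Big(15\int_{|\ell|\ge\delta}\bar\xi\,da\,d\sigma\Big)^2\le225\,\delta^{-3}\Big(\int_Bh\Big)^2.\qquad∎$$

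**Lemma 6.** *For each joining $P$ and $\zeta>0$ there is $R$ such that the following holds for any two generic sequences $\omega,\omega'$ with limit $J$.*

1) *There is $h\in\mathcal H_R$ with $\mathbb E_J|\Delta^{12}-h(z)|\le\zeta$.*

2) *Suppose that $\langle\lambda^2\rangle\ge\beta_1$, $\zeta\le\beta_1/8$ and $\mathbb E_J\Delta^{12}\le\beta_1/4$. Then, along a subsequence, at least $\beta_1T/(4r_0)$ points $p\in\omega$ have both of these properties: $g(\theta_zp)\ne0$ for some $z\in B_T$, and there is $p'\in\omega'$ with $(v',y')\in[-r_0,r_0]^{d-1}$ and $|a-a'|+T|v-v'|\le5R$.*

*Proof.* We ignore all points with $(v,y)\notin[-r_0,r_0]^{d-1}$. Counting functions are evaluated at $\theta_z\omega$ or $\theta_z\omega'$, the latter case being indicated by a prime. Let $N:=N_{r_0}+N'_{r_0}$, and let $R\ge2r_0$ be an integer.

*Step 1: pairing the lines.* A *bundle* is the set of all points of one tuple having a given slope. It has at most $k$ points. We discard a bundle if two of its points satisfy $|a-a'|>2R$. We also discard any two bundles of the same tuple that contain points with $|a-a'|\le6R$ and $0<T|v-v'|\le2R$.

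Let $N^*(z)$ count the discarded points $p$ with $g(\theta_zp)\ne0$. For $T\ge2R/\delta$, we have on $B_T$
$$N^*\le W_{r_0,R}+W'_{r_0,R}+V_{11R,\delta}+V'_{11R,\delta}.$$
Letting $\delta\to0$ gives
$$\limsup_n\operatorname{Av}_TN^*\le2\,\mathbb E_PW_{r_0,R}.\tag{13}$$

We pair a remaining bundle of $\omega$ with a remaining bundle of $\omega'$ if they contain points with $|a-a'|\le2R$ and $T|v-v'|\le R$. By the discarding rules, each bundle has at most one partner.

Let $b$ run through the pairs and the remaining single bundles. Let $\lambda_b(z)$ be the sum of $k^{-1}g(\theta_zp)$ over the points of $b$ belonging to $\omega$, and define $\lambda'_b$ similarly. Put
$$f_b:=(\lambda_b-\lambda'_b)^2,\qquad F:=\sum_bf_b.$$

*Step 2: comparison with a local function.* Give the points of $\omega$ the weight $c_p=1/k$, and those of $\omega'$ the weight $c_p=-1/k$. Define
$$S_\delta(\omega,\omega'):=\sum_{p,p'}c_pc_{p'}\,g(p)g(p')\big(1-|v_p-v_{p'}|/\delta\big)_+,$$
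where $p,p'$ run through both tuples. This function is continuous. As $\delta\to0$, it converges in $L^1(J)$ to $S:=\sum_v(\lambda-\lambda')^2$. We claim that, for $R$ large depending only on $P$ and $\zeta$,
$$\limsup_{\delta\to0}\limsup_n\operatorname{Av}_T|S_\delta(\theta_z\omega,\theta_z\omega')-F(z)|\le\zeta.\tag{14}$$

Let $Z(z)$ count the pairs $p\in\omega$, $p'\in\omega'$ with $\theta_zp,\theta_zp'\in[-r_0,r_0]^d$ and $R/T<|v-v'|\le\delta$. If instead $|v-v'|\le R/T$ and $z\in B_T$, then $|a-a'|\le2R$, so the two bundles are paired unless one is discarded. Therefore, on $B_T$,
$$|S_\delta-F|\le2NN^*+V_{r_0,\delta}+V'_{r_0,\delta}+2Z+\frac R{\delta T}N^2.$$
By (13) and uniform integrability, only $Z$ remains to be estimated.

A given pair contributes to $Z$ on a parallelogram. Relax the condition on $\theta_zp'$ to $\theta_zp'\in[-R,R]^d$. This multiplies the area by $R/r_0$. If the first parallelogram meets $B_T$, then the second lies in $B_{CT}$ with $C=C(r_0)$, because $|v-v'|>R/T$. Hence
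$$\operatorname{Av}_TZ\le C^2r_0R^{-1}\operatorname{Av}_{CT}\tilde Z,$$
where $\tilde Z$ is the relaxed count.

Where $V'_{R,2\delta}=0$, all points $p'$ counted with a given $p$ have the same slope, so there are at most $k$ of them. Thus
$$\tilde Z\le kN_{r_0}+N_{r_0}N'_R\,\mathbf 1_{\{V'_{R,2\delta}>0\}}.$$
The mean of the last term vanishes as $n\to\infty$ and then $\delta\to0$, by uniform integrability. So $Z$ contributes $O(1/R)$, and (14) follows. We also take $R$ so large that the right-hand side of (13) is at most $\zeta$.

*Step 3: the macroscopic limit.* Choose a line of $b$ as the axis of $f_b$. Then condition (a) holds. We have
$$w_b(s)=\|\varphi-U_s\varphi'\|^2_{L^2(\mathbb R)},$$
where $\varphi=\lambda_b(\cdot,0)$, $\varphi'=\lambda'_b(\cdot,0)$, and $U_s$ is translation by $sT(v'-v)$. For a single bundle, $w_b$ is constant. It follows that
$$w_b\le\|\varphi\|_1+\|\varphi'\|_1,\qquad|\partial_sw_b|\le2R\|\partial_ag\|_\infty\|\varphi'\|_1.$$
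Since $U_s$ is a unitary group, the triangle inequality gives
$$\sqrt{w_b(s)}\le2\sqrt{w_b\big(\tfrac{s+s'}2\big)}+\sqrt{w_b(s')}.$$
So $w_b$ satisfies (12).

By genericity, the rescaled measures with weights $\|\varphi\|_1$, and those with weights $\|\varphi'\|_1$, are asymptotically bounded by $da\,\sigma(dv)$. Passing to a subsequence, we obtain a system of strips with $h:=h_\xi\in\mathcal H_R$.

*Step 4: averaging.* Let $A_L$ denote the mean over translations by vectors in $B_L$. We claim that
$$\lim_{L\to\infty}\limsup_n\operatorname{Av}_T|A_LF(z)-h(z/T)|^2=0.\tag{15}$$
The functions $A_Lf_b$ form a system of strips with the same $\xi$. Divide the slopes into short intervals $I$, and write $F=\sum_IF_I$ and $h=\sum_Ih_I$. For non-adjacent $I$ and $I'$, Lemma 1 gives
$$\operatorname{Av}_T(A_LF_I\,A_LF_{I'})\to\operatorname{Av}_1(h_Ih_{I'}).$$

Let $\tilde I$ be the union of $I$ and its neighbours. For large $T$, we have $F_I\le u_{\tilde I}+u'_{\tilde I}$. Hence
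$$\limsup_n\operatorname{Av}_T(A_LF_I)^2\le4\,\mathbb E_P(A_Lu_{\tilde I})^2,$$
and the right-hand side tends to $4\sigma(\tilde I)^2$ as $L\to\infty$. The sum $\sum_I\sigma(\tilde I)^2$ is arbitrarily small. So the iterated upper limit of $\operatorname{Av}_T(A_LF)^2$ is at most $\operatorname{Av}_1h^2$. Together with the weak convergence in Lemma 1, this proves (15).

Combine (14) and (15), and let $n\to\infty$, $\delta\to0$, $L\to\infty$ in this order. The shell $B_{T+L}\setminus B_T$ is negligible by uniform integrability. In passing to $J$, we may approximate $h$ by continuous functions, since the law of $z$ is fixed. By the ergodic theorem, $A_LS\to\Delta^{12}$ in $L^1(J)$. This proves 1).

*Step 5: counting the pairs.* The function $\sum_v\lambda^2$ differs from the continuous function $S_\delta(\omega,\varnothing)$ by at most $V_{r_0,\delta}$. Its mean over $B_T$ therefore tends to $\langle\lambda^2\rangle\ge\beta_1$. On the other hand,
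$$\sum_v\lambda^2\le F+N^*+\sum_{b\text{ a pair}}\lambda_b^2.$$
The means of $F$ and $N^*$ total at most $\beta_1/4+2\zeta\le\beta_1/2$ in the limit. Each $\lambda_b^2$ has mean at most $4r_0/(\pi T)$. Hence at least $\beta_1T/(4r_0)$ pairs contribute for large $n$. Each of them contains a point $p$ as in 2). ∎

Fix $C_0\ge r_0$ so large that $g(\theta_zp)\ne0$, $z\in B_T$, $T\ge1$ imply $|a|\le(C_0-1)T$. We call a point *relevant at scale $T$* if $|a|\le C_0T$ and $(v,y)\in[-C_0,C_0]^{d-1}$.

**Proposition 1.** *There exist a joining $P$ on some $\Omega_k$, an open neighbourhood $\mathcal U$ of $\mathbf S(P)$, an integer $M'$, and constants $\eta,\varrho,c,C,T_0>0$ with the following properties. Let $T\ge T_0$, and consider only tuples $\omega$ with $\mathbf S_T(\omega)\in\mathcal U$.*

1) *Among any $M'$ tuples at mutual distances $d_T\le\eta$, two are at distance at most $\eta/10$.*

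2) *If $d_T(\omega,\omega')\le\eta/5$, then $d_{(1+\varrho)T}(\omega,\omega')\le\eta$.*

3) *If $d_T(\omega,\omega')\le\eta$, then for at least $cT$ relevant points $p\in\omega$ there is a relevant point $p'\in\omega'$ with $|a-a'|+T|v-v'|\le C$.*

4) *Each tuple has at most $CT$ relevant points.*

*Proof.* Take $M$ and $\Delta_*$ from Lemma 4. By Lemma 5, we can choose $\eta$ with $\eta^2\le\beta_1/4$ so that, for every $R$ and $h\in\mathcal H_R$,
$$\operatorname{Av}_1h\le2\eta^2\quad\text{implies}\quad\operatorname{Av}_1h^2\le\tfrac14\Delta_*\operatorname{Av}_1h.$$
Suppose that $\eta^2/200\le\operatorname{Av}_1h\le2\eta^2$. The set $\{h>\Delta_*/2\}$ then carries at most half of the integral of $h$, and the set $\{h<\eta^2/800\}$ at most a quarter. Consequently,
$$\operatorname{Av}_1\mathbf 1_{\{\eta^2/800\le h\le\Delta_*/2\}}\ge\pi_0:=\frac{\eta^2}{400\Delta_*}.\tag{16}$$

Next, choose $0<\varepsilon\le\beta$ with $64\varepsilon/\kappa<\eta^2/800$, and a joining $P$ with $\mathcal E(P)\ge\mathcal E_*-\varepsilon$. Choose $0<\zeta\le\eta^2/400$ with $8000M^2\zeta/\eta^2<\pi_0$, and take $R$ from Lemma 6. Let $\mathcal K\subset\mathcal H_R$ be a finite $\zeta$-net for the norm $\operatorname{Av}_1|\cdot|$. By Ramsey's theorem, there is $M'$ such that any colouring of the pairs of an $M'$-point set by $\mathcal K$ has a monochromatic $M$-point subset.

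The point $\mathbf S(P)$ has a countable base of neighbourhoods. It therefore suffices to show that none of 1)–4) can fail for all terms of generic sequences.

Suppose that 1) fails, and pass to a limit $J$ of the $M'$ sequences. By Lemma 6 and the choice of $M'$, there are $M$ of them and a single $h\in\mathcal K$ such that
$$\mathbb E_J|\Delta^{il}-h(z)|\le2\zeta\quad(i\ne l).$$
By (11), $\eta^2/200\le\operatorname{Av}_1h\le2\eta^2$. Markov's inequality and (16) now give an ergodic component in which
$$\eta^2/800\le h(z)\le\Delta_*/2,\qquad|\Delta^{il}-h(z)|\le\eta^2/4000\le h(z)/5\quad(i\ne l).$$
This contradicts Lemma 4 with $\Delta_0=6h(z)/5$.

For 2), the annulus $B_{(1+\varrho)T}\setminus B_T$ contributes to $d^2_{(1+\varrho)T}$ at most $2(1-(1+\varrho)^{-2})\,\mathbb E_Pu^2$ in the limit. This is less than $\eta^2/2$ for a small rational $\varrho$. Statement 3) follows from (6), (11) and Lemma 6. Statement 4) follows from genericity. ∎

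## 4 The measure $\mu$ as a mixed Poisson measure

Given sets $E_{D,n}\subset\mathbb R^n$ for $D,n\in\mathbb N$, we call $\gamma\in\Gamma_X$ *exceptional* if there is $D$ such that, for every $n$, $\gamma$ contains $n$ distinct points with $(v_1,\dots,v_n)\in E_{D,n}$.

**Theorem 1.** *For each $d\ge2$ there exist Borel sets $E_{D,n}\subset\mathbb R^n$ of Hausdorff dimension at most $D$ with the following property. Every ergodic measure $\mu$ satisfying (A1)–(A3) is either a Poisson measure with intensity $da\otimes m$, or is concentrated on exceptional configurations.*

*Consequently, a measure satisfying (A1)–(A3) that gives no mass to exceptional configurations is a mixture of such Poisson measures.*

*Proof.* For each ergodic non-Poisson $\mu$, Proposition 1 provides a joining $P_\mu$ and an open set $\mathcal U\ni\mathbf S(P_\mu)$. Properties 1)–4) are deterministic statements about $\mathcal U$, the function $g$ and the constants. Since $\mathbb R^{\mathbb N}$ is second countable, for each $k$ countably many of these open sets cover all the points $\mathbf S(P_\mu)$. We fix one such set $\mathcal U$, together with its function $g$ and its constants.

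*Step 1: polynomially many patterns.* Let $T_i:=(1+\varrho)^i$, and fix $i_0$ with $T_{i_0}\ge T_0$. Put
$$\Omega_0:=\{\omega\in\Omega_k:\ \mathbf S_{T_i}(\omega)\in\mathcal U\text{ for all }i\ge i_0\}.$$
By 4), the functions $z\mapsto u(\theta_z\omega)$, $\omega\in\Omega_0$, are uniformly bounded and uniformly Lipschitz on $B_{T_{i_0}}$. So $\Omega_0$ is a finite union of sets of $d_{T_{i_0}}$-diameter at most $\eta$.

By 1), a subset of $\Omega_0$ of $d_{T_i}$-diameter at most $\eta$ splits into at most $M'$ sets of $d_{T_i}$-diameter at most $\eta/5$. By 2), these sets have $d_{T_{i+1}}$-diameter at most $\eta$. Choose an integer $D$ with $(1+\varrho)^{D-1}\ge M'$. For each $T=T_i$, we obtain an $\eta$-net $\mathcal N_T\subset\Omega_0$ for $d_T$ with
$$|\mathcal N_T|=O(T^{D-1}).$$

*Step 2: the exceptional sets.* Fix integers $n$, $K$ and $L\ge C$. A *window* is an interval $[jL,(j+1)L)$ of values of $a$ that meets $[-C_0T,C_0T]$. It is *light* for $\omega'\in\mathcal N_T$ if at most $K$ relevant points of $\omega'$ have their coordinate $a'$ within distance $C$ of it. By 4), at most $3CT/K$ windows are not light.

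For every $\omega'\in\mathcal N_T$ and every light window, form all $n$-tuples of slopes of these at most $K$ points, allowing repetitions. This gives a set $Y_T\subset\mathbb R^n$ with $|Y_T|=O(T^D)$. Let $E$ be the set of vectors lying within distance $C/T_i$ of $Y_{T_i}$, in the maximum norm, for infinitely many $i$. Since $\sum_iT_i^{D-s}<\infty$ for $s>D$, we have $\dim_HE\le D$.

Define $E_{D,n}$ as the union of the sets $E$ over all $i_0,K,L$ and over those of our countably many sets $\mathcal U$ whose exponent is $D$. It is a Borel set of dimension at most $D$.

*Step 3: these sets occur.* Let $\mu$ be ergodic and not Poisson. Take $\mathcal U\ni\mathbf S(P_\mu)$ from our countable family, and fix $n$. By (10), we can choose $i_0$ with $P_\mu(\Omega_0)\ge3/4$. Choose $L$ so that, for large $T$, there are at most $cT/(3kn)$ windows.

Let $N^{(j)}$ be the number of relevant points of $\omega$ in the $j$-th window. These numbers have bounded second moments. So there is $K_1$ such that $\sum_j(N^{(j)})^2\le K_1T$ with probability at least $3/4$. Choose $K$ with $(3CK_1/K)^{1/2}\le c/3$.

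Let $T=T_i$ be large, and let $\omega\in\Omega_0$ satisfy this bound on the second moments. Take $\omega'\in\mathcal N_T$ with $d_T(\omega,\omega')\le\eta$, and call the points of $\omega$ described in 3) *matched*. There are at least $cT$ of them.

The windows with fewer than $kn$ matched points contain at most $cT/3$ matched points in total. By the Cauchy–Schwarz inequality, so do the windows that are not light. The other windows thus contain at least $cT/3$ matched points. By the Cauchy–Schwarz inequality again, there are at least $c^2T/(9K_1)$ of them. In each, some $\gamma_r$ has $n$ distinct points whose vector of slopes is within $C/T$ of $Y_T$.

This happens with probability at least $1/2$, and each $\gamma_r$ has the stationary law $\mu$. Hence, with $\mu$-probability bounded below uniformly in $i$, the set
$$\gamma\cap\big([0,L)\times[-C_0,C_0]^{d-1}\big)$$
contains such $n$ points. With positive probability, it does so for infinitely many $i$. The set is finite, so one $n$-tuple serves infinitely often, and its vector of slopes lies in $E_{D,n}$.

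The event that $\gamma$ contains such a tuple somewhere is invariant, so it has probability one. The exponent $D$ does not depend on $n$. This proves the first statement. The second follows by ergodic decomposition, because the sets $E_{D,n}$ do not depend on $\mu$. ∎

**Theorem 2.** *Let $\mu$ satisfy (A1) and (A2) and have correlation functions. Then $\mu$ is a mixture of Poisson measures with intensities $da\otimes m$. In particular, (2) holds, and the correlation functions do not depend on the positions $a_i$.*

*Proof.* The pairs of points with equal slopes form a Lebesgue null set, so (A3) holds. For each $D$, the set $E_{D,D+1}$ is Lebesgue null in $\mathbb R^{D+1}$. The mean number of $(D+1)$-point subconfigurations with slopes in this set is therefore zero. Thus almost no configuration is exceptional, and Theorem 1 applies. ∎

**Corollary 1.** *A translation invariant process of lines in $\mathbb R^2$, or of hyperplanes in $\mathbb R^d$, that has locally finite intensity and correlation functions is a mixture of translation invariant Poisson processes.*

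*Proof.* Outside a null set, each hyperplane has the form $x=a+vt+y\cdot t'$. Translations in $(x,t)$ act by the maps $\theta_z$, so Theorem 2 applies. Every measure $da\otimes m$ is invariant under all translations. ∎

**Corollary 2.** *Let $d\ge2$, and let $\mu$ be an $\mathrm{SL}_d(\mathbb R)\ltimes\mathbb R^d$-invariant probability measure on $\Gamma_X$ with finite intensity. If $\mu$ has correlation functions, or more generally gives no mass to exceptional configurations, then it is a mixture of Poisson measures with constant intensities.*

*Proof.* The maps $\theta_z$ belong to the group. For a fixed configuration, almost every rotation makes the second coordinates of its points distinct, so (A3) holds. By Theorem 1 and the proof of Theorem 2, $\mu$ is a Cox process whose directing measure is invariant under translations along the first axis.

The law of the directing measure is determined by $\mu$, and so it is rotation invariant. The directing measure is therefore almost surely invariant along every coordinate axis. Hence it is a multiple of Lebesgue measure. ∎

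We return to the inverse problem. Theorem 2 of [1] states that a normalized $\star$-positive definite measure $\rho$ is a correlation measure under two growth conditions. First, $\rho(\Gamma_\Lambda^{(n)})\le C_\Lambda^n$ for each compact $\Lambda$. Second, each compact set has a finite cover by relatively compact open sets $\Lambda_i$ with $\rho(\Gamma^{(n)}_{\Lambda_i})\le(2+\epsilon)^{-n}$ for some $\epsilon>0$. The first condition also makes the corresponding process unique [13].

**Corollary 3.** *Let $\rho$ be a normalized measure on $\Gamma_{X,0}$ that satisfies these growth conditions and has densities solving (1) in the sense of distributions. Then $\rho$ is $\star$-positive definite if and only if it has the form (2).*

*Proof.* A measure of the form (2) is a correlation measure, so it is $\star$-positive definite. Conversely, positive definiteness gives $\rho=\rho_\mu$ for a unique $\mu$. By (1), $\rho$ is invariant under the maps $\theta_z$. By uniqueness, so is $\mu$, and Theorem 2 applies. ∎

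**Remark 1.** The second alternative in Theorem 1 does occur. In Kallenberg's random lattice, all slopes lie in a set $v_0+\mathbb Zv_1+\mathbb Zv_2$. Their $n$-tuples therefore lie in a countable union of subspaces of dimension at most three.

**Remark 2.** In Theorem 2, Lebesgue measure may be replaced by any reference measure $da\otimes m_0$ whose slope marginal locally gives each interval $I$ mass $O(|I|^s)$, for some $s>0$. Indeed, the $n$-th power of such a marginal vanishes on sets of dimension less than $ns$.
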